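\documentclass{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{claim}{Claim}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\en}{\mathrm{en}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}

\begin{document}
\title{Optimal Shortcuts and Linear-Space\\Approximate Distance Oracles for Planar Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A shortcut of a digraph is an arc of its transitive closure. Adding shortcuts lets reachable nodes be reached in fewer hops. For paths and trees, the optimal tradeoff between shortcuts and hops has been known since the 1980s, and it is governed by the inverse Ackermann function $\alpha$.

Chazelle asked about the planar case. In 1995, Thorup proved that linearly many shortcuts bring any planar digraph down to $O(\alpha(n)\log^2n)$ hops.

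We determine the optimal number of hops. The same tool also improves distance oracles.
\begin{itemize}
\item In any planar digraph on $n$ nodes, at most $n$ shortcuts suffice for $O(\alpha(n))$ hops. For every $i\geq2$, $O(n\lambda_i(n))$ shortcuts suffice for $2i$ hops. Both bounds match the lower bounds for a single path.
\item For any fixed $\epsilon>0$, a planar digraph with integer lengths at most $N$ has a $(1+\epsilon)$--approximate distance oracle with space $O(n)$ and query time $O(\log\log(nN))$. The best earlier space bound at this query time was $o(n\log(nN))$.
\end{itemize}
(Notation: $\lambda_i$ is the inverse of the $i$th row of Ackermann's function; for example, $\lambda_2(n)=\Theta(\log^*n)$.)
\end{abstract}

\section{Introduction}

A {\em shortcut} of a digraph $G$ is an arc $(u,v)$ such that $v$ is reachable from $u$. A set of shortcuts {\em gives $h$ hops} if, once it is added to $G$, every node reaches each of its reachable nodes by a path of at most $h$ arcs. Small sets that give few hops are used in parallel reachability algorithms and, under the name {\em transitive-closure spanners}, in property testing and access control~\cite{Tho92,BGJ12}.

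Let $A_1(x)=2^x$, and let $A_{i+1}(x)$ be the result of applying $A_i$ to $1$ exactly $x$ times. Define
\[
\lambda_i(n)=\min\{x\geq1:A_i(x)\geq n\},\qquad \alpha(n)=\min\{i\geq1:A_i(3)\geq n\}.
\]
For a directed path and fixed $i$, the number of shortcuts needed for $2i$ hops is $\Theta(n\lambda_i(n))$. With $\Theta(n)$ shortcuts, the best number of hops is $\Theta(\alpha(n))$~\cite{Yao82,AS87}. Inverse-Ackermann bounds also hold for trees~\cite{Cha87,AS87} and for bounded treewidth~\cite{CZ00}. For general digraphs, linearly many shortcuts may leave polynomially many hops~\cite{Hes03}.

The planar case was raised by Chazelle~\cite{Cha87} and taken up by Thorup~\cite{Tho95}, who obtained $O(\alpha(n)\log^2n)$ hops with a linear number of shortcuts. Bhattacharyya et al.~\cite{BGJ12} gave bounds for few hops, also for minor-free digraphs (see Table~\ref{tab}). To the best of our knowledge, these are the best published bounds. They exceed the bounds for a path by logarithmic factors, which come from a recursion on separators.

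A similar overhead appears in {\em distance oracles}. A $(1+\epsilon)$--approximate oracle returns, for any two nodes, a value between their distance and $1+\epsilon$ times that distance. For fixed $\epsilon$, undirected planar graphs have such oracles with linear space and constant query time~\cite{LW21}. The same bounds hold for reachability in planar digraphs~\cite{HRT15}.

Less is known about distances in planar digraphs. Thorup's oracle~\cite{Tho04} uses space $O(n\log n\log(nN))$, and Le and Wulff-Nilsen~\cite{LW21} reduced this to $o(n\log(nN))$ at the same query time. Linear space can be had by keeping Thorup's labels only on the boundary of an $r$--division, as in~\cite{KKS11}, but the query time then becomes polylogarithmic.

\begin{table}[h]
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Shortcuts & Hops & Reference\\
\hline\hline
$O(n)$ & $O(\alpha(n)\log^2n)$ & \cite{Tho95}\\
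$O(n\log^2n)$ & $2$ & \cite{BGJ12}\\
$O(n\log n\cdot\lambda_i(n))$ & $O(i)$ & \cite{BGJ12}\\
\hline
$O(n\lambda_i(n))$ & $2i$, for $i\geq2$ & Theorem~\ref{thm:short} (optimal)\\
$n$ & $O(\alpha(n))$ & Theorem~\ref{thm:short} (optimal)\\
\hline\hline
Space & Query & Reference\\
\hline\hline
$O(n\log n\log(nN))$ & $O(\log\log(nN))$ & \cite{Tho04}\\
$O(n)$ & $\log^{O(1)}(nN)$ & method of \cite{KKS11}\\
$o(n\log(nN))$ & $O(\log\log(nN))$ & \cite{LW21}\\
\hline
$O(n)$ & $O(\log\log(nN))$ & Theorem~\ref{thm:oracle}\\
\hline
\end{tabular}
\end{center}
\caption{Shortcut sets (top) and $(1+\epsilon)$--approximate distance oracles for fixed $\epsilon$ (bottom) in planar digraphs. Space is counted in words.\label{tab}}
\end{table}

Our main result settles the planar shortcut question: from four hops on, planar digraphs obey the same tradeoff as a path.

\begin{theorem}\label{thm:short}
Let $G$ be a planar digraph on $n$ nodes.
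\begin{enumerate}
\item For any $i\geq2$, there is a set of $O(n\lambda_i(n))$ shortcuts that gives $2i$ hops. The hidden constant does not depend on $i$.
\item There is a set of at most $n$ shortcuts that gives $O(\alpha(n))$ hops.
\end{enumerate}
\end{theorem}

Our second result makes the oracle's space linear while keeping Thorup's query time for fixed $\epsilon$. We use the word RAM with words of $\Omega(\log(nN))$ bits, so that a distance fits in a word.

\begin{theorem}\label{thm:oracle}
For any planar digraph on $n$ nodes with arc lengths in $\{0,\dots,N\}$ and any $\epsilon\in(0,1/2]$, there is a $(1+\epsilon)$--approximate distance oracle with space $O(n\epsilon^{-2}\log(1/\epsilon))$ words and query time $O(\epsilon^{-5}+\log\log(nN))$.
\end{theorem}

Both constructions are deterministic and run in polynomial time.

\paragraph{Techniques}
We start from the key idea of Sommer's oracle for undirected planar graphs~\cite{Som11} (see also~\cite{KST13}). The graph is divided so that each node faces only a constant number of separator paths. All nodes share one small set of {\em portals} on these paths, only the portals carry expensive labels, and the construction recurses in small pieces.

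In an undirected graph, equally spaced portals can be shared, because a separator path can be walked in both directions. In a digraph, a node can only move forward along the path, and moving to the next portal may skip the exit it needs. Nor can a piece be replaced by a small planar digraph on its boundary, since such a digraph may need quadratic size~\cite{GHP20,KW26}.

Our new ingredient is a directed form of shared portals (Theorem~\ref{thm:portals}). For any $k$ targets there are $O(k^{3/2})$ portals such that each node needs only $O(1)$ of them to reach all of its reachable targets. A piece with $r$ nodes has $k=O(\sqrt r)$ boundary nodes, so it gets only $O(r^{3/4})$ portals.

The remaining tools are known. Layers and connections to directed separator paths are due to Thorup~\cite{Tho04}. The inverse-Ackermann recursion follows~\cite{Yao82,AS87}. Nested divisions with short local records were used for oracles in~\cite{LW21}.

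\section{Preliminaries}

Digraphs are planar and have non-negative arc lengths. The input $G$ has no loops, repeated arcs or isolated nodes, so it has $O(n)$ arcs. Paths in a digraph are directed unless stated otherwise, and $d_H$ denotes distance in $H$. To treat reachability, we set all lengths to zero. The lemmas of this section are known or are variants of known statements. We include proofs where we need a particular form.

\subsection{Recursive $r$--divisions}

A partition of the arcs of $G$ splits $G$ into subgraphs called {\em pieces}. A {\em boundary node} is a node that lies in more than one piece, and $\partial R$ denotes the set of boundary nodes in piece $R$.

\begin{lemma}[Frederickson~\cite{Fre87}; Klein, Mozes, and Sommer~\cite{KMS13}]\label{lem:div}
Let $r_1,\dots,r_J$ be integers such that $r_1$ exceeds a suitable constant, $r_{j+1}\geq2r_j$, and $r_J\geq n$. There are partitions of the arcs of $G$, called {\em levels} $1,\dots,J$, each refining the next, with the following properties. If $r_j<n$, level $j$ has $O(n/r_j)$ pieces, each with $O(r_j)$ nodes and $O(\sqrt{r_j})$ boundary nodes. Otherwise, its only piece is $G$.
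\end{lemma}

Fix one arc at each node $v$, and let $R_j(v)$ be the level-$j$ piece containing this arc. Then $R_1(v)\subseteq R_2(v)\subseteq\cdots$. The {\em level of a path} is the largest $j$ such that the path contains a boundary node of level $j$, or $0$ if there is no such $j$.

\begin{lemma}\label{lem:path}
Let $\pi$ be a path of level $j$ from $u$ to $v$. Then $\pi$ lies in $R_{j+1}(u)=R_{j+1}(v)$. For $1\leq l\leq j$, let $s_l$ and $s'_l$ be the first and last level-$l$ boundary nodes on $\pi$. Then:
\begin{itemize}
\item $s_l\in\partial R_l(u)$, and $\pi[u,s_l]$ lies in $R_l(u)$;
\item $s'_l\in\partial R_l(v)$, and $\pi[s'_l,v]$ lies in $R_l(v)$;
\item $s_1,\dots,s_j,s'_j,\dots,s'_1$ occur on $\pi$ in this order, possibly with repetitions.
\end{itemize}
\end{lemma}
\begin{proof}
A node that is not on the boundary at level $l$ has all its arcs in one level-$l$ piece. Hence a path cannot change pieces at such a node. The order follows because every boundary node of level $l+1$ is a boundary node of level $l$.
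\end{proof}

\subsection{Separators Made of Directed Paths}

A {\em root path} of a rooted tree is the undirected path from a node to the root.

\begin{lemma}[see Eppstein~\cite{Epp99}]\label{lem:td}
A connected planar graph on $r$ nodes with a rooted spanning tree has a tree decomposition with $O(r)$ bags and maximum degree three, in which every bag is the union of at most three root paths.
\end{lemma}

To obtain it, triangulate the graph, take the dual spanning tree, and give each face the root paths of its three corners. We combine this with the layering of Thorup~\cite{Tho04}.

\begin{lemma}\label{lem:skel}
For any planar digraph $H$ on $r$ nodes and any $\Delta>0$, there are
\begin{itemize}
\item a tree $\cT$ of maximum degree three on $O(r)$ {\em bags}, and a bag $\tau(v)$ for each node $v$,
\item node sets called {\em windows}, with every node in at most three of them, and
\item for each bag $z$ and window $W$, a list $\cQ(z,W)$ of at most nine paths of length at most $\Delta$,
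\end{itemize}
with the following property. Every path $\pi$ of length at most $\Delta$, say from $u$ to $v$, lies in a window $W$ such that $\pi$ meets a path of $\cQ(z,W)$ for every bag $z$ on the path of $\cT$ between $\tau(u)$ and $\tau(v)$.
\end{lemma}
\begin{proof}
Delete the arcs longer than $\Delta$. We may treat each weakly connected component separately and then chain the resulting trees together at leaves. So assume that $H$ is weakly connected.

Let $L_0$ consist of one node, the root, and write $L_{<g}=L_0\cup\dots\cup L_{g-1}$. For odd $g$, let $L_g$ consist of the nodes outside $L_{<g}$ at distance at most $\Delta$ {\em from} $L_{<g}$. For even $g>0$, use the distance {\em to} $L_{<g}$ instead. Until all nodes are covered, one of any two consecutive layers is non-empty.

Attach each $L_g$ to $L_{<g}$ by a shortest-path forest in the corresponding direction. This yields an undirected spanning tree. The part of a root path within one layer is a directed path of length at most $\Delta$. Let $\cT$ be the decomposition of Lemma~\ref{lem:td}, and let $\tau(v)$ be any bag containing $v$. The windows are the sets $L_g\cup L_{g+1}\cup L_{g+2}$. The list $\cQ(z,W)$ consists of the parts of the three root paths of $z$ in the three layers of $W$.

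Let $L_g$ be the lowest layer met by $\pi$, say at node $y$. Nodes of $\pi$ after $y$ are within distance $\Delta$ from $y$, and nodes before $y$ are within distance $\Delta$ to $y$. One of $g+1,g+2$ is odd and the other is even, so $\pi$ lies in $W=L_g\cup L_{g+1}\cup L_{g+2}$. Since $\cT$ is a tree decomposition, $\pi$ meets every bag between $\tau(u)$ and $\tau(v)$. It does so at a node of $W$.
\end{proof}

\subsection{Entries and Exits}

Fix $H$, $\Delta$, and $\epsilon\in(0,1]$. Let $Q$ be a path of length at most $\Delta$, and let $x(q)$ be the length of its prefix ending at $q$. Write $q\preceq q'$ if $q$ is not after $q'$ on $Q$. For integers $a,b$ of absolute value at most $\lceil2/\epsilon\rceil$, define the {\em entries} of $u$ and the {\em exits} of $v$ by
\begin{align*}
\en_a(u)&=\text{the first $q\in Q$ with } d_H(u,q)-x(q)\leq a\epsilon\Delta,\\
\ex_b(v)&=\text{the last $q\in Q$ with } x(q)+d_H(q,v)\leq b\epsilon\Delta,
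\end{align*}
whenever such nodes exist. These play the role of the connections in~\cite{Tho04}.

\begin{lemma}\label{lem:entry}
(i) If $\en_a(u)\preceq p\preceq\ex_b(v)$, then $d_H(u,p)+d_H(p,v)\leq(a+b)\epsilon\Delta$.

(ii) If a shortest path from $u$ to $v$ has length at most $\Delta$ and meets $Q$, then there are $a,b$ with $\en_a(u)\preceq\ex_b(v)$ and $(a+b)\epsilon\Delta\leq d_H(u,v)+2\epsilon\Delta$.
\end{lemma}
\begin{proof}
For (i), put $q=\en_a(u)$ and $q'=\ex_b(v)$. The walk from $u$ to $q$, along $Q$ to $q'$, and on to $v$ visits $p$. Its length is $d_H(u,q)-x(q)+x(q')+d_H(q',v)$.

For (ii), let $y$ be a common node of the two paths. Choose $a=\lceil(d_H(u,y)-x(y))/(\epsilon\Delta)\rceil$ and $b=\lceil(x(y)+d_H(y,v))/(\epsilon\Delta)\rceil$. Both are in range, their sum obeys the bound, and $\en_a(u)\preceq y\preceq\ex_b(v)$.
\end{proof}

\subsection{Distance Labels and Hubs}

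\begin{lemma}[after Thorup~\cite{Tho04}]\label{lem:label}
For any planar digraph $H$ on at most $r$ nodes, any $\Delta>0$ and any $\epsilon\in(0,1]$, the nodes can be given labels of $O(\epsilon^{-1}\log^2r)$ bits with the following property. From the labels of $u$ and $v$ one computes, in time $O(1/\epsilon)$, an upper bound on $d_H(u,v)$. If $d_H(u,v)\leq\Delta$, this bound is at most $d_H(u,v)+2\epsilon\Delta$.
\end{lemma}
\begin{proof}
Take the centroid tree of the tree $\cT$ of Lemma~\ref{lem:skel}. It has depth $O(\log r)$, and each bag has at most three children. The lowest common ancestor of two bags lies on the path of $\cT$ between them.

The label of $v$ holds the names of its windows and the $O(\log r)$--bit address of $\tau(v)$ in the centroid tree. For each ancestor $z$ of $\tau(v)$, including $\tau(v)$, each window $W\ni v$, and each $Q\in\cQ(z,W)$, it also holds the indices on $Q$ of all entries and exits of $v$.

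The decoder finds the lowest common ancestor $z$ of $\tau(u)$ and $\tau(v)$ by a most-significant-bit computation on the addresses~\cite{FW93}. For each common window $W$ and each $Q\in\cQ(z,W)$, it minimizes $a+b$ subject to $\en_a(u)\preceq\ex_b(v)$. Entries and exits are monotone in $a$ and $b$, so one scan suffices. It returns the smallest value $(a+b)\epsilon\Delta$ found, or $\infty$ if there is none. Lemmas~\ref{lem:skel} and~\ref{lem:entry} give the bounds.
\end{proof}

\begin{lemma}[cf.~\cite{BGJ12}]\label{lem:hub}
In any planar digraph on at most $r$ nodes, each node $v$ can be given $O(\log^2r)$ {\em out-hubs}, reachable from $v$, and $O(\log^2r)$ {\em in-hubs}, which reach $v$, such that whenever $u$ reaches $v$, some out-hub of $u$ is an in-hub of $v$.
\end{lemma}
\begin{proof}
Use the previous construction with zero lengths and $\Delta=\epsilon=1$. Each node is associated with $O(\log r)$ paths. If $u$ reaches $v$, then $\en_0(u)\preceq\ex_0(v)$ on a path associated with both.

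Build a balanced binary search tree on each path. The out-hubs of $u$ are the ancestors of $\en_0(u)$ that are not before it. The in-hubs of $v$ are the ancestors of $\ex_0(v)$ that are not after it. Here a node counts as its own ancestor. The lowest common ancestor of $\en_0(u)$ and $\ex_0(v)$ is in both sets.
\end{proof}

\section{Optimal Shortcut Sets}

This section proves Theorem~\ref{thm:short}.

\subsection{Overview}

Both of our results rest on the following theorem, whose proof is in Section~\ref{sec:portals}.

\begin{theorem}[Shared Portals]\label{thm:portals}
Let $H$ be a planar digraph, $S$ a set of $k$ nodes, $\Delta>0$, and $\epsilon\in(0,1]$. There is a set $\Pi$ of $O(k^{3/2}/\epsilon)$ nodes, and for each node $u$ a set $\Out(u)\subseteq\Pi$ of $O(1/\epsilon)$ nodes reachable from $u$, with the following property. For every $t\in S$ with $d_H(u,t)\leq\Delta$, some $p\in\Out(u)$ satisfies
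\[
d_H(u,p)+d_H(p,t)\leq d_H(u,t)+\epsilon\Delta .
\]
\end{theorem}

We always apply this theorem to a piece $R$ and to its reverse, with $S=\partial R$. The nodes of the two sets $\Pi$ are the {\em portals of $R$}. We write $\Out_R(u)$ and $\In_R(u)$ for the two sets assigned to a node $u$ of $R$. A level-$j$ piece has $O(r_j^{3/4}/\epsilon)$ portals, so level $j$ has
\begin{equation}\label{eq:count}
O\bigl(n\,r_j^{-1/4}/\epsilon\bigr)
\end{equation}
portals, counted once per piece. A level whose only piece is $G$ has none.

In this section all lengths are zero and $\Delta=\epsilon=1$. Thus, if $u$ reaches $t\in\partial R$ within $R$, then some $p\in\Out_R(u)$ reaches $t$ within $R$.

A path of level $j$ is replaced as follows. We climb from its first node to a level-$j$ portal, cross to another level-$j$ portal through a hub, and descend to its last node. Climbing to every level in one hop costs $O(n)$ shortcuts per level. Climbing through intermediate portals is cheaper, and a tree on the levels tells us which ones to use.

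\subsection{A Tree on the Levels}

Let $\kappa_1\geq4$ be a sufficiently large constant, $\kappa_{j+1}=2^{\kappa_j}$, and $r_j=\kappa_j^{12}$. Let $J$ be the first index with $r_J\geq n$, and apply Lemma~\ref{lem:div}. Since $\kappa_j\geq A_2(j)$, we have $J\leq\lambda_2(n)\leq n$. Call a rooted tree on an interval of integers {\em increasing} if every parent is smaller than its children.

\begin{claim}\label{cl:tree}
For every $i\geq2$ there is an increasing tree on $\{0,\dots,J-1\}$ of depth at most $i-1$ in which $0$ has at most $\lambda_i(n)$ children and each $j\geq1$ has at most $A_2(j)$ children.
\end{claim}
\begin{proof}
Restricting an increasing tree to a prefix of its interval leaves an increasing tree, so intervals may be truncated freely.

We first show by induction on $h\geq1$ that, for every $j\geq1$, the interval $[j,A_{h+1}(j)]$ carries an increasing tree of depth at most $h$ in which each $j'$ has at most $A_2(j')$ children. For $h=1$, take a star.

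For $h\geq2$, put $j_0=j+1$ and $j_{s+1}=A_h(j_s)+1$. By induction, each interval $[j_s,A_h(j_s)]$ carries such a tree of depth at most $h-1$. Make the roots $j_s$ children of $j$. Induction on $s$ gives
\begin{equation}\label{eq:grow}
j_s>A_{h+1}(s)\qquad\text{for } s\geq1 .
\end{equation}
Hence the children $j_0,\dots,j_{j-1}$ suffice, and there are $j\leq A_2(j)$ of them.

It remains to treat the root $0$. For $i=2$, take a star. For $i\geq3$, apply the same step with $j=0$ and $h=i-1$. Inequality~\eqref{eq:grow} still holds, and it gives $j_s>n\geq J$ for $s=\lambda_i(n)$.
\end{proof}

\subsection{Construction}

Take the tree of Claim~\ref{cl:tree}. To {\em link} a node $p$ in a piece $R$ means to add the arcs from $p$ to $\Out_R(p)$ and from $\In_R(p)$ to $p$.

\begin{tabbing}
{\bf shortcut} $G$\\
(a) \= for each level-$1$ piece, add its transitive closure\\
(b) \> for each child $j$ of $0$ and each node $u$, link $u$ in $R_j(u)$\\
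(c) \> for each level $1\leq j<J$, each child $j'$ of $j$, each level-$j$ piece $R$, and each portal $p$ of $R$\\
\> \qquad \= link $p$ in the level-$j'$ piece containing $R$\\
(d) \> for each level $1\leq j<J$, each level-$j$ piece $R$, and each portal $p$ of $R$\\
\> \> add arcs from $p$ to its out-hubs and from its in-hubs to $p$,\\
\> \> with hubs computed in the level-$(j+1)$ piece containing $R$ (Lemma~\ref{lem:hub})
\end{tabbing}
Every added arc is a shortcut. Loops are omitted.

\paragraph{Number of shortcuts}
Step (a) adds $O(r_1n)=O(n)$ arcs, and step (b) adds $O(n\lambda_i(n))$ arcs. By~\eqref{eq:count}, level $j$ has $O(n/\kappa_j^3)$ portals. Each of them receives $O(\kappa_j)$ arcs in step (c), since $j$ has at most $\kappa_j$ children. Each receives $O(\log^2r_{j+1})=O(\kappa_j^2)$ arcs in step (d). Steps (c) and (d) therefore add
\begin{equation}\label{eq:upper}
\sum_jO(n/\kappa_j)=O(n/\kappa_1)
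\end{equation}
arcs, where the hidden constant does not depend on $\kappa_1$.

\paragraph{Number of hops}
Let $\pi$ be a path from $u$ to $v$, let $j$ be its level, and use the notation of Lemma~\ref{lem:path}. If $j=0$, step (a) gives one hop. Otherwise, let $0<l_1<\dots<l_h=j$ be the path from $0$ to $j$ in the tree, so that $h\leq i-1$.

We claim that, for $1\leq a\leq h$, there is a portal $p_a$ of $R_{l_a}(u)$ that is reached from $u$ by at most $a$ shortcuts and that reaches $s_{l_a}$ within $R_{l_a}(u)$. For $a=1$, this follows from Theorem~\ref{thm:portals} and step (b).

Suppose that $p_a$ is given. It reaches $s_{l_a}$, and from there $\pi$ continues to $s_{l_{a+1}}$. This whole walk lies in $R=R_{l_{a+1}}(u)$ and ends in $\partial R$. Hence some $p_{a+1}\in\Out_R(p_a)$ reaches $s_{l_{a+1}}$ within $R$. Step (c) added the arc $(p_a,p_{a+1})$, which proves the claim.

Symmetrically, there is a portal $q$ of $R_j(v)$ that is reachable from $s'_j$ within $R_j(v)$ and that reaches $v$ by at most $h$ shortcuts. The walk from $p_h$ through $s_j$ and $s'_j$ to $q$ lies in $R_{j+1}(u)=R_{j+1}(v)$. By step (d), $p_h$ reaches $q$ in two hops. The total is at most $2h+2\leq2i$, which proves part 1 of Theorem~\ref{thm:short}.

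\paragraph{At most $n$ shortcuts}
If $J=1$, then $n$ is bounded by a constant and no shortcuts are needed. Otherwise, take $i=\max\{2,\alpha(n)\}$, so that $0$ has at most three children. One of them is $1$. Make the others children of $1$. Then $1$ has at most $4\leq\kappa_1$ children, and the depth is at most $i$.

Perform only steps (c) and (d). By~\eqref{eq:upper}, they add at most $n$ arcs if $\kappa_1$ is large enough. Every omitted arc of steps (a) and (b) now joins two nodes that are connected by a path inside a level-$1$ piece. It can be replaced by $O(r_1)=O(1)$ original arcs. This gives $O(\alpha(n))$ hops and proves part 2.\qed

\section{Linear-Space $(1+\epsilon)$--Approximate Distance Oracle}

This section proves Theorem~\ref{thm:oracle}.

\subsection{Overview}

Let $m=\lceil\log_2(nN)\rceil$. By increasing $N$, we may assume that $m$ exceeds a large constant. The {\em scales} are $\Delta=2^0,2^1,\dots,2^{m+1}$. Linear space leaves us only a constant number of bits per node and scale. We obtain the oracle from the following structure, which has additive error.

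\begin{proposition}\label{prop:add}
Let $\delta\leq1/16$ be a power of $1/2$ with $\log(1/\delta)=O(m)$. There is a data structure of $O(nm\delta^{-2}\log(1/\delta))$ bits that, given $u$, $v$, and a scale $\Delta$, returns in time $O(\delta^{-5})$ an upper bound on $d_G(u,v)$. If $d_G(u,v)\leq\Delta$, this bound is at most $d_G(u,v)+16\delta\Delta$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
The search over scales follows~\cite{Tho04}. We round all answers down to integers, so we may assume $\epsilon\geq1/(nN)$. Build a coarse structure with $\delta=1/16$ and a fine one with $\epsilon/128<\delta\leq\epsilon/64$.

Let $d=d_G(u,v)$. Call a scale $\Delta$ {\em good} if the coarse answer is at most $2\Delta$. If $d\leq\Delta$, then $\Delta$ is good. If $\Delta$ is good, then $d\leq2\Delta$. So if $2^m$ is not good, we return $\infty$.

Otherwise, binary search finds in time $O(\log m)$ a good scale $\Delta\leq2^m$ such that $\Delta=1$ or $\Delta/2$ is not good. We query the fine structure at scale $2\Delta$, with error at most $\epsilon\Delta/2$. If $\Delta>1$, then $d>\Delta/2$, and the error is below $\epsilon d$. If $\Delta=1$, the error is below $1$, and rounding gives $d$.
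\end{proof}

To prove Proposition~\ref{prop:add}, apply Lemma~\ref{lem:div} with $r_1=\lceil\sqrt m\rceil$, $r_2=m^9$, and $r_3=\max\{n,2r_2\}$. Level-$2$ portals are rare enough to carry labels for $G$. Level-$1$ portals carry labels for their level-$2$ piece. Other nodes cannot afford a separate record for each scale, but a level-$1$ piece looks the same at most scales.

\subsection{Preprocessing Algorithm}

Let $\rho=O(\sqrt m)$ be a power of two that bounds the number of nodes in a level-$1$ piece. For such a piece $R$ and a scale $\Delta$, put $\gamma=\delta\Delta/\rho$. Obtain $R^\Delta$ from $R$ by deleting the arcs longer than $\Delta$ and replacing each remaining length $\ell$ by the integer $\lfloor\ell/\gamma\rfloor\leq\rho/\delta$. A simple path has fewer than $\rho$ arcs, so for all nodes $x,y$ of $R$,
\begin{equation}\label{eq:round}
d_R(x,y)\leq\gamma\,d_{R^\Delta}(x,y)+\delta\Delta,
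\qquad\text{and}\qquad
\gamma\,d_{R^\Delta}(x,y)\leq d_R(x,y)\ \text{ if } d_R(x,y)\leq\Delta .
\end{equation}
As $\Delta$ doubles, an arc is first absent, then takes $O(\log(\rho/\delta))$ positive values, and then has length zero. Hence there are only $O(\rho\log(\rho/\delta))$ distinct digraphs $R^\Delta$. We call them the {\em versions} of $R$.

For each version, compute portals by Theorem~\ref{thm:portals} with distance bound $\rho/\delta$ and accuracy $\delta$. The portals of $R$ {\em at scale $\Delta$} are those of $R^\Delta$. For a level-$2$ piece, the portals at scale $\Delta$ are computed in the piece itself, with distance bound $2\Delta$ and accuracy $\delta$. A portal is named by its index among the portals of its piece at the given scale.

\begin{tabbing}
{\bf preprocess} $G$\\
for each node $u$, with $R=R_1(u)$, store\\
\quad\=(1) \= the names of $R_1(u)$ and $R_2(u)$, and the index of $u$ in $R$\\
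\>(2) \> $d_R(u,v)$ for all $v$ in $R$, rounded up to $\log_2(1/\delta)+1$ significant bits\\
\>(3) \> for each version of $R$, the sets $\Out(u)$ and $\In(u)$, with distances in that version\\
for each scale $\Delta$ and each level-$1$ piece $R$, contained in the level-$2$ piece $R'$, store\\
\>(4) \> the number of the version $R^\Delta$\\
\>(5) \> for each portal $p$ of $R$, its label in $R'$\\
\>(6) \> for each portal $p$ of $R$, the sets $\Out_{R'}(p)$ and $\In_{R'}(p)$, with distances in $R'$\\
\>\> rounded up to multiples of $\delta\Delta$; omit members whose distance exceeds $4\Delta$\\
for each scale $\Delta$ and each level-$2$ piece $R'$, store\\
\>(7) \> for each portal of $R'$, its label in $G$
\end{tabbing}

The labels are those of Lemma~\ref{lem:label}, with distance bound $2\Delta$ and accuracy $\delta$. Records of one kind are padded to a common length and kept in a packed array. Any field can then be located by arithmetic and read in constant time. If $r_1\geq n$, only items (1) and (2) are stored.

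\begin{claim}
The structure occupies $O(nm\delta^{-2}\log(1/\delta))$ bits.
\end{claim}
\begin{proof}
Item (1) takes $O(nm)$ bits. A rounded distance in item (2) takes $O(\log(m/\delta))$ bits in floating-point form. So does a portal with its distance in item (3), and so does a version number in item (4). These three items therefore take
\[
O\bigl(n\sqrt m\,\delta^{-1}\log^2(m/\delta)\bigr)=O(nm\delta^{-2})
\]
bits in total.

By~\eqref{eq:count}, each scale has $O(nm^{-1/8}/\delta)$ level-$1$ portals. Each of them takes $O(\delta^{-1}(\log^2m+\log(1/\delta)))$ bits in items (5) and (6). Each scale has $O(nm^{-9/4}/\delta)$ level-$2$ portals, and each of them takes $O(m^2/\delta)$ bits in item (7). Summing over the $m+2$ scales gives the claim.
\end{proof}

\subsection{Query Algorithm}

All portals below are those at scale $\Delta$. For $p\in\Out(u)$ in item (3), with $R=R_1(u)$, put $\hat d(u,p)=\gamma\,d_{R^\Delta}(u,p)+\delta\Delta$. Define $\hat d(q,v)$ for $q\in\In(v)$ in the same way. For pairs stored in item (6), $\hat d$ denotes the stored distance. We write $\tilde d_H$ for the estimate obtained from labels in $H$.

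\begin{tabbing}
{\bf query} $(u,v,\Delta)$\\
return the smallest of the following candidates, or $\infty$ if there is none\\
\quad\= {\em (i)}\quad \= if $R_1(u)=R_1(v)$: the value in item (2)\\
\> {\em (ii)} \> if $R_2(u)=R_2(v)=R'$: for all $p\in\Out(u)$ and $q\in\In(v)$,\\
\>\> \qquad\= $\hat d(u,p)+\tilde d_{R'}(p,q)+\hat d(q,v)$\\
\> {\em (iii)} \> for all $p\in\Out(u)$, $q\in\In(v)$, $p'\in\Out_{R_2(u)}(p)$, and $q'\in\In_{R_2(v)}(q)$,\\
\>\>\> $\hat d(u,p)+\hat d(p,p')+\tilde d_G(p',q')+\hat d(q',q)+\hat d(q,v)$
\end{tabbing}

\paragraph{Running time}
There are $O(\delta^{-4})$ candidates, and each takes time $O(1/\delta)$.

\paragraph{Stretch analysis}
Every term is an upper bound on the distance in $G$ between its two arguments. Hence every candidate is at least $d=d_G(u,v)$.

Suppose that $d\leq\Delta$. Let $\pi$ be a shortest path from $u$ to $v$, and use the notation of Lemma~\ref{lem:path}. If $\pi$ has level $0$, candidate {\em (i)} is at most $(1+\delta)d$.

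Otherwise, put $R=R_1(u)$. We have $d_R(u,s_1)=d_G(u,s_1)\leq\Delta$, and so $d_{R^\Delta}(u,s_1)\leq\rho/\delta$ by~\eqref{eq:round}. Theorem~\ref{thm:portals} gives $p\in\Out(u)$ with
\[
d_{R^\Delta}(u,p)+d_{R^\Delta}(p,s_1)\leq d_{R^\Delta}(u,s_1)+\rho.
\]
Multiplying by $\gamma$ and using~\eqref{eq:round}, we get
\begin{equation}\label{eq:first}
\hat d(u,p)+d_R(p,s_1)\leq d_G(u,s_1)+3\delta\Delta .
\end{equation}
Choose $q\in\In(v)$ symmetrically for $s'_1$.

If $\pi$ has level $1$, it lies in $R'=R_2(u)=R_2(v)$. Then
\[
\hat d(u,p)+d_{R'}(p,q)+\hat d(q,v)\leq d+6\delta\Delta\leq2\Delta .
\]
The labels add at most $4\delta\Delta$, so a candidate of type {\em (ii)} is at most $d+10\delta\Delta$.

If $\pi$ has level $2$, put $R'=R_2(u)$. The subpath $\pi[s_1,s_2]$ lies in $R'$, so~\eqref{eq:first} gives
\[
\hat d(u,p)+d_{R'}(p,s_2)\leq d_G(u,s_2)+3\delta\Delta\leq2\Delta .
\]
Theorem~\ref{thm:portals} supplies $p'\in\Out_{R'}(p)$ at an extra cost of $2\delta\Delta$. Its distance from $p$ is below $4\Delta$, so it was not omitted. Rounding costs another $\delta\Delta$, and thus
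\[
\hat d(u,p)+\hat d(p,p')+d_{R'}(p',s_2)\leq d_G(u,s_2)+6\delta\Delta .
\]
Choose $q'$ symmetrically for $s'_2$. With $d_G(p',q')$ in place of $\tilde d_G(p',q')$, the corresponding candidate of type {\em (iii)} is at most $d+12\delta\Delta\leq2\Delta$. The labels add at most $4\delta\Delta$. This proves Proposition~\ref{prop:add}.\qed

\section{Shared Portals in Planar Digraphs}\label{sec:portals}

It remains to prove Theorem~\ref{thm:portals}. We call the nodes of $S$ {\em targets}.

\subsection{Overview}

Suppose that a separator path carries a portal at every exit of every target. A node that enters the path can then advance to the next portal without passing an exit. So the portals can be shared by all nodes.

The difficulty is their number. To isolate the targets we need about $k$ separator paths, and placing all exits on all of them gives about $k^2$ portals. For $k=\sqrt r$, that is the whole piece. We therefore divide in two stages, each with $O(\sqrt k)$ paths per region. A node then faces $O(1)$ paths per stage, and a target places exits on only $O(\sqrt k)$ paths.

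\subsection{Dividing the Tree of Bags}

The following standard claim takes the place of the shortest-path $r$--division of~\cite{Som11}.

\begin{claim}\label{cl:divide}
Let the vertices of a tree have non-negative integer weights with sum $k$, and let $s\geq0$ be an integer. There is a set $Z$ of at most $2k/(s+1)$ vertices such that each component left by removing $Z$ has weight at most $s$ and at most two neighbors in $Z$.
\end{claim}
\begin{proof}
Root the tree. While the remaining weight exceeds $s$, select a deepest vertex whose remaining subtree has weight more than $s$, and delete that subtree. At most $k/(s+1)$ vertices are selected. Removing them from the original tree leaves components of weight at most $s$.

Let $Z$ be the closure of the selected set under lowest common ancestors. This at most doubles its size. A component has at most one neighbor above it. It also has at most one below it, since the lowest common ancestor of two such neighbors would lie in the component.
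\end{proof}

Apply Lemma~\ref{lem:skel} to $H$ and $\Delta$. For a window $W$, let $k_W=|S\cap W|$.

\begin{claim}\label{cl:assign}
For each window $W$, one can assign a set $X_W(u)$ of at most four bags to each $u\in W$, and a set $Y_W(t)$ of at most $4\sqrt{k_W}$ bags to each $t\in S\cap W$, such that the path of $\cT$ between $\tau(u)$ and $\tau(t)$ always contains a bag of $X_W(u)\cap Y_W(t)$.
\end{claim}
\begin{proof}
Give each bag $z$ the weight $|\{t\in S\cap W:\tau(t)=z\}|$. Claim~\ref{cl:divide} with $s=\lfloor\sqrt{k_W}\rfloor$ yields a set $Z$ of at most $2\sqrt{k_W}$ bags. Apply the claim again, with $s=0$, to each component $K$ of $\cT-Z$. This yields a set $Z_K$ of at most $2\sqrt{k_W}$ bags that contains every bag of positive weight in $K$.

If $\tau(t)$ lies in a component $K$, let $Y_W(t)=Z\cup Z_K$. Otherwise, let $Y_W(t)=Z$.

If $\tau(u)\in Z$, let $X_W(u)=\{\tau(u)\}$. Otherwise, $\tau(u)$ lies in a component $K$, and we put the neighbors of $K$ in $Z$ into $X_W(u)$. If $\tau(u)\in Z_K$, we also add $\tau(u)$. If not, we add the neighbors in $Z_K$ of the component of $K-Z_K$ that contains $\tau(u)$.

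Walk in $\cT$ from $\tau(u)$ to $\tau(t)$. If the walk meets $Z$, its first bag in $Z$ belongs to both sets. If not, it stays in one component $K$ and ends in $Z_K$. Its first bag in $Z_K$ then belongs to both sets.
\end{proof}

\subsection{Choosing the Portals}

Entries and exits are taken with accuracy $\epsilon/2$.

\begin{tabbing}
{\bf portals} $(H,S,\Delta,\epsilon)$\\
for each window $W$, each target $t\in W$, each $z\in Y_W(t)$, and each $Q\in\cQ(z,W)$\\
\qquad\= add all exits of $t$ on $Q$ to $\Pi$\\
for each window $W$, each node $u\in W$, each $z\in X_W(u)$, and each $Q\in\cQ(z,W)$\\
\> for each entry $q$ of $u$ on $Q$\\
\>\qquad add to $\Out(u)$ the first node of $\Pi$ on $Q$ that is not before $q$, if there is one
\end{tabbing}

\paragraph{Number of portals}
A target lies in at most three windows. In each of them it adds $O(1/\epsilon)$ exits on each of $O(\sqrt k)$ paths. Hence $|\Pi|=O(k^{3/2}/\epsilon)$.

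A node $u$ considers at most $3\cdot4\cdot9$ paths and $O(1/\epsilon)$ entries on each, so $|\Out(u)|=O(1/\epsilon)$. Every entry of $u$ is reachable from $u$, and so is every later node of its path.

\paragraph{Stretch analysis}
Let $t\in S$ with $d_H(u,t)\leq\Delta$, and let $\pi$ be a shortest path from $u$ to $t$. Let $W$ be the window that Lemma~\ref{lem:skel} provides for $\pi$. By Claim~\ref{cl:assign}, some bag $z\in X_W(u)\cap Y_W(t)$ lies between $\tau(u)$ and $\tau(t)$. Therefore $\pi$ meets a path $Q\in\cQ(z,W)$.

By Lemma~\ref{lem:entry}(ii), there are $a,b$ with $\en_a(u)\preceq\ex_b(t)$ on $Q$ and $(a+b)\epsilon\Delta/2\leq d_H(u,t)+\epsilon\Delta$. Since $z\in Y_W(t)$, the exit $\ex_b(t)$ is in $\Pi$. Since $z\in X_W(u)$, the first node $p$ of $\Pi$ on $Q$ that is not before $\en_a(u)$ is in $\Out(u)$. Thus $\en_a(u)\preceq p\preceq\ex_b(t)$, and Lemma~\ref{lem:entry}(i) gives
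\[
d_H(u,p)+d_H(p,t)\leq d_H(u,t)+\epsilon\Delta .
\]
This completes the proof of Theorem~\ref{thm:portals}.\qed

\section{Conclusion}

Portals can be shared in planar digraphs, provided that they are placed at the exits of the targets and in two stages. This gives the optimal number of hops for linearly many shortcuts, and the optimal number of shortcuts for every fixed even number of hops from four on. We do not determine the optimum for three hops.

Our oracle has linear space for fixed $\epsilon$, but its query time is not constant. All of the non-constant time is spent on finding the scale. If the distance is known up to a constant factor, Proposition~\ref{prop:add} refines it to a factor $1+\epsilon$ in constant time. A constant-factor oracle for planar digraphs with linear space and constant query time would therefore give the same bounds for every fixed $\epsilon$. We leave its existence open.

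\end{document}
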